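\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Scattering resonances of convex polygons: asymptotic distribution and the inverse problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
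\maketitle

\begin{abstract}
We determine the scattering resonances of an arbitrary sound-soft convex polygon in every logarithmic neighbourhood of the real axis. A side of length $L$ generates strings of resonances along the curves $\Im k=-(2a+3/2)L^{-1}\log\Re k+\cO(1)$, $a=0,1,2,\ldots$, and these account for all but finitely many resonances in each such neighbourhood. This gives the sharp resonance-free region and a Weyl law with bounded remainder. We deduce that the resonances determine the side lengths of every convex polygon. Among convex polygons they determine, up to congruence, every polygon with distinct sides and distinct angles, every triangle, and every regular polygon. The proofs rest on an exact system of integral equations for the non-oscillatory amplitudes of the waves diffracted by the corners.
\end{abstract}

\section{Introduction}\label{sec:intro}

The scattering resonances of a bounded obstacle are the complex wavenumbers $k$ at which the exterior problem for the Helmholtz equation has a nontrivial outgoing solution. Their real and imaginary parts are the rates at which waves near the obstacle oscillate and decay. Two basic questions are where they lie when $\Re k$ is large, and whether they determine the obstacle; see \cite{DZ,Zw} for reviews. Precise answers are known for few geometries. For a smooth strictly convex obstacle the resonances recede from the real axis at least like $(\Re k)^{1/3}$, and under a curvature pinching condition the nearest ones lie in bands \cite{SZ99}. Corners bring them much closer, because waves can be diffracted back and forth between corners indefinitely. For a sound-soft convex polygon, however, not even the resonances nearest the real axis appear to have been located.

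In this paper we settle the first question in every region $\Im k\geq-\rho_0\log\Re k$, for all sound-soft convex polygons, with no genericity assumption. If the side lengths are $L_1,\ldots,L_n$, the resonances form strings along the curves
\begin{equation}\label{eq:curves}
\Im k=-\frac{2a+3/2}{L_j}\log\Re k+\cO(1),\qquad j=1,\ldots,n,\quad a=0,1,2,\ldots,
\end{equation}
each pair $(j,a)$ contributing $L_j/\pi$ resonances per unit length. We give their positions up to an error that tends to zero. We then answer the second question, within the class of convex polygons, for an explicit open dense set of shapes and for all triangles and regular polygons. For other polygons with repeated sides or angles we recover the side lengths, but uniqueness remains open.

Our starting point is the idea behind the hybrid numerical-asymptotic method of Chandler-Wilde, Hewett, Langdon and Twigger \cite{CHLT}, which builds on \cite{CL,HLM}. One represents the solution in a canonical domain whose boundary extends the sides of the polygon, so that the diffracted field is carried by integrals over the extensions. One then factors out the known phase, and rotates the contour of integration through $\pi/4$ to expose an amplitude that does not oscillate. In \cite{CHLT} this is done for real $k$, in order to bound the amplitudes and approximate them by polynomials. Here we close the representations into an exact system of equations for the amplitudes, valid for complex $k$. Its Fredholm determinant vanishes precisely at the resonances.

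The main difficulty is that the deeper curves in \eqref{eq:curves} cannot be seen from the leading order diffraction coefficients. Below the first curve the wave grows at each passage along the longest side, so the series of multiple diffractions diverges. The later strings are governed by determinants of arbitrarily high derivatives of the diffraction coefficients, and one must show that none of these vanishes. They turn out to be moment determinants of an indefinite matrix weight. Convexity fixes their signature.

The paper is arranged in the following way. In \S\ref{sec:prob} we define the resonances and write down the integral equations. The asymptotic results are stated in \S\ref{sec:asymp}. In \S\ref{sec:det} we prove that the zeros of the determinant are the resonances, and in \S\ref{sec:proof} we locate these zeros. The inverse problem is treated in \S\ref{sec:inverse}, and \S\ref{sec:disc} discusses what remains open.

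It remains to place these results in the literature. Baskin and Wunsch \cite{BW} proved that nontrapping polygons have a logarithmic resonance-free region. Galkowski \cite{Ga} showed that its slope can be taken arbitrarily close to $1/(2\ell)$, where $\ell$ is the largest distance between corners. We find the true slope for convex polygons to be $3/(2\max_jL_j)$. The closest earlier work is that of Hillairet and Wunsch \cite{HW}, who found the first string of resonances on a manifold with cone points. They assume a unique longest geodesic between cone points, with nonzero diffraction coefficients at its ends. For a sound-soft convex polygon these geodesics run along the sides, where the coefficients vanish. Burq \cite{Bu} obtained strings generated by a ray trapped between a single corner and an analytic obstacle. Our comparison of the terms in a determinant follows the Newton polygon argument used in \cite{DMW} for delta potentials on the line.

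Positive results on the inverse resonance problem include those for the ball \cite{HZ} and for certain symmetric pairs of analytic obstacles \cite{Ze}. Convex polygons have recently been recovered from a different kind of data, namely measurements of diffracted waves \cite{BCLX}, and generic polygons are determined by their Steklov spectrum \cite{KLPPS}. As for the tools, using the traces on the extended sides as unknowns is also the basis of the half-space matching method \cite{BFT,BCF}. The transform we apply at each corner belongs to the Sommerfeld--Malyuzhinets technique \cite{BLG}.

\section{Problem statement and integral equation formulation}\label{sec:prob}

Let $\Omega\subset\R^2$ be a bounded open convex polygon with boundary $\Gamma$ and exterior $D$. Its vertices $P_1,\ldots,P_n$, $n\geq3$, are numbered anticlockwise modulo $n$. The open side $\Gamma_j$ joins $P_j$ to $P_{j+1}$ and has length $L_j$. The exterior angle at $P_j$ is $\omega_j\in(\pi,2\pi)$, and the unit normal $\bn$ points into $D$. We write $L_{\min}$ and $L_{\max}$ for the extreme side lengths. Constants $c,C>0$ are independent of $k$, and complex powers take their principal values.

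For $\Im k>0$ let $\cR(k):=(-\Delta-k^2)^{-1}$ be the resolvent of the Dirichlet Laplacian in $D$. Fix $\chi\in C_0^\infty(\R^2)$ equal to one near $\overline\Omega$. Then $\chi\cR(k)\chi$ continues meromorphically through the positive real axis to $\Re k>0$, with singular Laurent coefficients of finite rank \cite{SZ91}, \cite[Chapter 4]{DZ}. Its poles are the \emph{resonances}. The \emph{multiplicity} of a resonance is the rank of the residue of $k\chi\cR(k)\chi$, and resonances are always counted with multiplicity.

Each side gives two \emph{directed sides}. For a directed side $e$ let $o(e)$ be its initial vertex, $L_e$ its length and $\bar e$ its reversal. Let $\gamma_e$ be the ray that starts at $o(e)$ and points in the direction opposite to $e$. Thus $\gamma_e$ and $\gamma_{\bar e}$ are the two extensions of the side.

The Poisson kernel of the strip $\{(\tau,\theta):0<\theta<\omega\}$, for data on $\theta=0$, is
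\[
p_\omega(\tau,\theta):=\frac1{2\omega}\,\frac{\sin(\pi\theta/\omega)}{\cosh(\pi\tau/\omega)-\cos(\pi\theta/\omega)} .
\]
Its Fourier transform in $\tau$ is $\sinh((\omega-\theta)\mu)/\sinh(\omega\mu)$. We define reflection and transmission kernels
\begin{align*}
R_\omega(\tau,\sigma)&:=p_\omega(\tau-\sigma,\pi)-p_\omega(\tau+\sigma,\pi),\\
T_\omega(\tau,\sigma)&:=p_\omega(\tau-\sigma,\omega-\pi)-p_\omega(\tau+\sigma,\omega-\pi).
\end{align*}
Then
\begin{equation}\label{eq:sine}
R_\omega(\tau,\sigma)=\frac2\pi\int_0^\infty\widehat R_\omega(\mu)\sin\mu\tau\,\sin\mu\sigma\,\rd\mu,
\end{equation}
and likewise for $T_\omega$, where
\begin{equation}\label{eq:mult}
0<\widehat R_\omega(\mu):=\frac{\sinh((\omega-\pi)\mu)}{\sinh\omega\mu}<\widehat T_\omega(\mu):=\frac{\sinh\pi\mu}{\sinh\omega\mu}.
\end{equation}
These inequalities hold because $\pi<\omega<2\pi$. For directed sides $e,f$ put
\begin{equation}\label{eq:S}
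S_{e,f}:=\begin{cases}R_{\omega_j},&e=f,\ o(e)=P_j,\\ T_{\omega_j},&e\neq f,\ o(e)=o(f)=P_j,\\0,&o(e)\neq o(f).\end{cases}
\end{equation}
Let $\delta:=\frac14\min_j(\omega_j-\pi)<\pi/4$. The kernels $S_{e,f}$ are odd in each variable. They are holomorphic for $|\Im\tau|+|\Im\sigma|\leq3\delta$, where
\begin{equation}\label{eq:Sbound}
|S_{e,f}(\tau,\sigma)|\leq C\big(\re^{-|\Re(\tau-\sigma)|/2}+\re^{-|\Re(\tau+\sigma)|/2}\big).
\end{equation}

We shall integrate along the contour
\[
\cC:=\{s+\ri\delta\tanh(s/\delta):s\geq0\},
\]
which leaves the origin at angle $\pi/4$. On $\cC$ the function $\re^{\ri k\cosh\tau}$ decays doubly exponentially whenever $k$ lies in the sector
\[
\Sigma:=\{k\neq0:-\delta<\arg k<\pi-\delta\}.
\]
Moreover $\cosh\tau-1=2\sinh^2(\tau/2)$, and $\arg\sinh(\tau/2)$ stays in a compact subset of $(0,\pi/2)$, with limits $\pi/4$ and $\delta/2$ at the two ends of $\cC$. Hence, for some $c_0\in(0,\delta)$,
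\begin{equation}\label{eq:gauss}
\Re\big(\ri k(\cosh\tau-1)\big)\leq-c_0|k||\tau|^2,\qquad\tau\in\cC,\quad|\arg k|\leq c_0 .
\end{equation}

Let $\cH:=L^2(\cC)^{2n}$, with components indexed by directed sides and with the bilinear pairing $\langle a,b\rangle:=\sum_e\int_\cC a_eb_e\,\rd\tau$. For $k\in\Sigma$ define
\[
(Sb)_e(\tau):=\sum_f\int_\cC S_{e,f}(\tau,\sigma)b_f(\sigma)\,\rd\sigma,\qquad
(E(k)b)_e(\tau):=\re^{\ri kL_e\cosh\tau}b_{\bar e}(\tau),
\]
and $M(k):=SE(k)$. The operator $S$ is bounded on $\cH$, by \eqref{eq:Sbound} and Schur's test.

\begin{lem}\label{lem:trace}
$M(k)$ is a holomorphic family of trace class operators in $\Sigma$. Let $|\arg k|\leq c_0$, $|k|\geq1$ and $A:=\max_j|\re^{\ri kL_j}|$. Then $\|M(k)\|\leq CA$. For each integer $N\geq2$, $M(k)$ differs from an operator of rank at most $2nN$ by an operator of trace norm at most $C_NA|k|^{-N/2}$.
\end{lem}

\begin{proof}
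The norm bound follows from \eqref{eq:gauss}. Replacing each $S_{e,f}(\tau,\sigma)$ by its Taylor polynomial in $\sigma$ of degree less than $N$ gives an operator of rank at most $2nN$. By Cauchy's formula the Taylor remainder is
\[
\frac1{2\pi\ri}\int_{|\Im w|=2\delta}S_{e,f}(\tau,w)\,\frac{(\sigma/w)^N}{w-\sigma}\,\rd w ,
\]
a superposition of rank one kernels. Here $|w-\sigma|\geq\delta$, the function $|w|^{-N}$ is integrable, and $\|S_{e,f}(\cdot,w)\|_{L^2(\cC)}\leq C$. So the remainder contributes an operator of trace norm at most $C_N\max_j\|\sigma^N\re^{\ri kL_j\cosh\sigma}\|_{L^2(\cC)}$. This is locally bounded in $\Sigma$, which with weak holomorphy gives the first claim. The last claim follows from \eqref{eq:gauss}.
\end{proof}

We may therefore define
\[
F(k):=\det(I-M(k)),\qquad k\in\Sigma .
\]
The following theorem, proved in \S\ref{sec:det}, reduces our problem to the study of $F$.

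\begin{thm}\label{thm:det}
The resonances in $\Sigma$ are the zeros of $F$, and the multiplicity of each resonance equals the order of the zero.
\end{thm}

\section{High frequency asymptotics of the resonances}\label{sec:asymp}

The constants in our asymptotic formulae are built from the moments
\[
R^{(l)}_\omega:=\frac2\pi\int_0^\infty\mu^{2l+2}\widehat R_\omega(\mu)\,\rd\mu,\qquad
T^{(l)}_\omega:=\frac2\pi\int_0^\infty\mu^{2l+2}\widehat T_\omega(\mu)\,\rd\mu .
\]
Define $S^{(l)}_{e,f}$ from these by the rule \eqref{eq:S}. By \eqref{eq:sine}, near the origin,
\begin{equation}\label{eq:taylor}
S_{e,f}(\tau,\sigma)=\sum_{a,b\geq0}(-1)^{a+b}S^{(a+b)}_{e,f}\,\frac{\tau^{2a+1}\sigma^{2b+1}}{(2a+1)!\,(2b+1)!}.
\end{equation}
In particular, differentiating $p_\omega(\tau,\pi)$ at $\tau=0$ and writing $x:=\pi^2/(2\omega)\in(\pi/4,\pi/2)$, we find
\begin{equation}\label{eq:alphabeta}
\alpha(\omega):=R^{(0)}_\omega=\frac4{\pi^4}\,\frac{x^3\cos x}{\sin^3x},\qquad
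\beta(\omega):=\frac{R^{(1)}_\omega}{R^{(0)}_\omega}=\frac4{\pi^2}\Big(\frac{3x^2}{\sin^2x}-x^2\Big).
\end{equation}

Let $\bm=(m_e)$ assign a nonnegative integer to each directed side, and let $|\bm|:=\sum_em_e$. Put
\begin{equation}\label{eq:h}
h_\bm:=(-1)^{|\bm|}\det\Big[S^{(a+b)}_{e,\bar f}\Big]_{(e,a),(f,b)},\qquad0\leq a<m_e,\quad0\leq b<m_f ,
\end{equation}
with $h_{\mathbf 0}:=1$. We call $\bm$ \emph{symmetric} if $m_e=m_{\bar e}$ for all $e$, and then write $m_j$ for the value on $\Gamma_j$. In that case, exchanging the columns $(f,b)$ and $(\bar f,b)$ makes the matrix block diagonal, with one block for each vertex. Hence
\begin{equation}\label{eq:hsym}
h_\bm=\prod_{j=1}^n(-1)^{m_j}B(\omega_j;m_{j-1},m_j).
\end{equation}
Here $B(\omega;a,b)$ is the determinant, in the monomial basis, of the quadratic form
\begin{equation}\label{eq:form}
(\phi,\psi)\mapsto\frac2\pi\int_0^\infty\Big(\widehat R_\omega\,(\phi^2+\psi^2)+2\widehat T_\omega\,\phi\psi\Big)\mu^2\,\rd\mu
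\end{equation}
on pairs of real polynomials in $\mu^2$, of degrees less than $a$ and less than $b$ respectively.

\begin{lem}\label{lem:nonzero}
If $\bm$ is symmetric then $h_\bm\neq0$.
\end{lem}

\begin{proof}
We may suppose that $a\geq b$ in \eqref{eq:form}. By \eqref{eq:mult} the form is positive definite on the $a$-dimensional subspace $\psi=0$. It is negative definite on the $b$-dimensional subspace $\phi=-\psi$. As the whole space has dimension $a+b$, the form is nondegenerate.
\end{proof}

\begin{defn}
For $\rho\geq0$, the side $\Gamma_j$ is \emph{critical at $\rho$} if $\rho L_j=2a+3/2$ for some integer $a\geq0$. We call $\rho$ a \emph{critical slope} if some side is critical at $\rho$. The symmetric index $\bm(\rho)$ is given by
\[
m_j(\rho):=\#\{a\in\{0,1,2,\ldots\}:2a+3/2<\rho L_j\}.
\]
\end{defn}

Let $\mathcal J(\rho)$ be the set of directed sides that are critical at $\rho$; it contains both directions of each critical side. For $e\in\mathcal J(\rho)$ both $2\rho L_e$ and $\rho L_e-1/2$ are positive integers. With $\mathbf 1_J$ denoting the indicator of $J$, we define the polynomial
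\begin{equation}\label{eq:Q}
Q_\rho(z):=\sum_{J\subset\mathcal J(\rho)}h_{\bm(\rho)+\mathbf 1_J}\prod_{e\in J}\frac{\sqrt{\pi/2}\;z^{2\rho L_e}}{(\rho L_e-1/2)!\;L_e^{\rho L_e}} .
\end{equation}
The indices belonging to $J=\emptyset$ and $J=\mathcal J(\rho)$ are symmetric. So Lemma \ref{lem:nonzero} shows that $Q_\rho(0)\neq0$ and that $Q_\rho$ has degree exactly
\begin{equation}\label{eq:d}
d(\rho):=4\rho\sum_{\Gamma_j\text{ critical at }\rho}L_j .
\end{equation}
Denote its roots, with repetition, by $z_{\rho,1},\ldots,z_{\rho,d(\rho)}$, and fix a logarithm of each. Finally, let
\[
U(\rho_0):=\{k:\Re k\geq2,\ |\Im k|\leq\rho_0\log\Re k\}.
\]
We can now state the main result, whose proof occupies \S\ref{sec:proof}.

\begin{thm}\label{thm:main}
Let $\Omega$ be any convex polygon, and let $\rho_0>0$ not be a critical slope. There are $q_0,c>0$ such that, apart from finitely many, the resonances in $U(\rho_0)$ can be listed as
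\begin{equation}\label{eq:main}
k_{\rho,l,q}=4\pi\rho q-\frac{\pi\rho}2-\ri\rho\log(4\pi\rho q)-2\ri\rho\log z_{\rho,l}+\cO(q^{-c}).
\end{equation}
Here $\rho$ runs over the critical slopes less than $\rho_0$, $1\leq l\leq d(\rho)$, and $q$ runs over the integers $q\geq q_0$.
\end{thm}

\begin{cor}\label{cor:weyl}
\begin{enumerate}[(i)]
\item For some $C$ there are no resonances with $\Re k\geq C$ and $\Im k\geq C-\frac3{2L_{\max}}\log\Re k$. The constant $3/(2L_{\max})$ cannot be increased.
\item If $\rho_0$ is not a critical slope, the number of resonances in $U(\rho_0)$ with $\Re k\leq K$ is
\begin{equation}\label{eq:weyl}
\frac K\pi\sum_{j=1}^nL_j\,m_j(\rho_0)+\cO(1),\qquad K\to\infty .
\end{equation}
\item If only one side has length $L_{\max}$, and $\omega,\omega'$ are the exterior angles at its ends, then the resonances on the first curve are, for large integers $q$,
\[
k_q=\frac1{L_{\max}}\Big(\pi\big(q+\tfrac14\big)-\frac\ri2\log\frac{2\pi^2q^3}{\alpha(\omega)\alpha(\omega')}\Big)+\cO(q^{-c}).
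\]
\end{enumerate}
\end{cor}

\begin{proof}
The smallest critical slope is $3/(2L_{\max})$, which gives (i). A critical slope $\rho$ contributes $d(\rho)K/(4\pi\rho)+\cO(1)$ to the count, so (ii) follows from \eqref{eq:d}. In case (iii), \eqref{eq:Q} reads $Q_\rho(z)=1-\frac\pi2\alpha(\omega)\alpha(\omega')L_{\max}^{-3}z^6$, and we insert its six roots into \eqref{eq:main}.
\end{proof}

\begin{rem}
In the language of the Geometrical Theory of Diffraction, a wave crossing $\Gamma_j$ is multiplied by $\re^{\ri kL_j}k^{-3/2}$, up to a constant. A factor $k^{-1/2}$ comes from cylindrical spreading, and a factor $k^{-1}$ from the vanishing of the field at grazing incidence. Each higher transverse profile of the wave costs a further $k^{-2}$. The curves \eqref{eq:curves} are where these losses balance the growth of $\re^{\ri kL_j}$. Sides that are critical at the same slope are coupled through $Q_\rho$.
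\end{rem}

\section{Proof of Theorem \ref{thm:det}}\label{sec:det}

The proof passes through the exterior Dirichlet-to-Neumann map $\Lambda(k):H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma)$. For $\Im k>0$ this takes $g$ to $\partial u/\partial\bn$, where $u\in H^1(D)$ solves $\Delta u+k^2u=0$ with $u=g$ on $\Gamma$. We first express $\Lambda(k)$ in terms of $(I-M(k))^{-1}$, for imaginary $k$ (Lemma \ref{lem:rep}). We then show that boundary data can excite every amplitude in $\cH$ (Lemma \ref{lem:dense}), so that no pole is lost in this formula. The multiplicities are compared in \S\ref{sub:mult}.

Let $\cV$ be the space of smooth functions on $\Gamma$ that vanish near the vertices. It is dense in $H^{1/2}(\Gamma)$ \cite[Chapter 3]{Mc}. For $g\in\cV$ let $g_e(s)$ be the value of $g$ on $e$ at distance $s$ from $o(e)$, and put
\[
(\cL_kg)_e(\tau):=-\ri k\sinh\tau\int_0^{L_e}g_e(s)\,\re^{\ri ks\cosh\tau}\,\rd s .
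\]
Since $g_e$ vanishes near $s=0$, $\cL_kg$ is a holomorphic function of $k\in\Sigma$ with values in $\cH$.

\begin{lem}\label{lem:rep}
For $g,h\in\cV$ there is a function $\lambda_{g,h}$, holomorphic in $\Sigma$, such that
\begin{equation}\label{eq:rep}
\int_\Gamma h\,\Lambda(k)g\,\rd s=\lambda_{g,h}(k)+\frac1\pi\big\langle(I-M(k))^{-1}S\cL_kg,\ \cL_kh\big\rangle
\end{equation}
for $k=\ri\kappa$ with $\kappa>0$ sufficiently large.
\end{lem}

\begin{lem}\label{lem:dense}
For each $k\in\Sigma$ the subspace $\cL_k\cV$ is dense in $\cH$.
\end{lem}

\subsection{Proof of Lemma \ref{lem:rep}}

Let $u$ be the solution with data $g$ and $k=\ri\kappa$. It is bounded, continuous in $\overline D$, and smooth up to the open sides. With $r$ denoting distance from $o(e)$, define the amplitudes
\[
b_e(\tau):=\kappa\sinh\tau\int_0^\infty u|_{\gamma_e}(r)\,\re^{-\kappa r\cosh\tau}\,\rd r .
\]
They are odd, and they are bounded and holomorphic in $|\Im\tau|\leq\delta$.

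\emph{Step 1: the half-planes.} By convexity, the line through $\Gamma_j$ bounds a half-plane contained in $D$. As in \cite[\S3.1]{CHLT}, we represent $u$ in this half-plane by its trace on the line. The Dirichlet-to-Neumann map of the half-plane is the Fourier multiplier $-\sqrt{\xi^2+\kappa^2}$. The part of the trace on $\Gamma_j$ itself therefore contributes
\[
2\int_{\Gamma_j}\int_{\Gamma_j}\frac\ri4H^{(1)}_0(k|s-s'|)\big(k^2g(s)h(s')-g'(s)h'(s')\big)\,\rd s\,\rd s'
\]
to the left side of \eqref{eq:rep}. The sum of these terms over $j$ is holomorphic in $\Sigma$, and we call it $\lambda_{g,h}$. At distance $y>0$ from the diagonal, the kernel of the multiplier is
\[
\frac{\kappa K_1(\kappa y)}{\pi y}=\frac{\kappa^2}\pi\int_0^\infty\re^{-\kappa y\cosh\tau}\sinh^2\tau\,\rd\tau .
\]
For a point of $e$ and a point of $\gamma_e$ we have $y=s+r$, so the exponential factorises. Fubini's theorem gives
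\begin{equation}\label{eq:half}
\int_\Gamma h\,\Lambda(k)g\,\rd s=\lambda_{g,h}(k)+\frac1\pi\sum_e\int_0^\infty b_e\,(\cL_kh)_e\,\rd\tau .
\end{equation}

\emph{Step 2: the wedges.} Fix $e$, let $f$ be the other directed side leaving $o(e)$, and let $\omega$ be the exterior angle there. Take polar coordinates $(r,\theta)$ at $o(e)$, with $\theta=0$ on $e$ and $\theta=\omega$ on $f$. By convexity the whole wedge $0<\theta<\omega$ lies in $D$, and $\gamma_e$ is the ray $\theta=\pi$. Put
\[
V(\tau,\theta):=\int_0^\infty u(r,\theta)\,W(r,\tau)\,\frac{\rd r}r,\qquad W(r,\tau):=\kappa r\sinh\tau\,\re^{-\kappa r\cosh\tau}.
\]
Then $V$ is odd in $\tau$, and it is bounded and continuous on $\R\times[0,\omega]$. With $\mathcal A:=(r\partial_r)^2-\kappa^2r^2$ we have
\[
u_{\theta\theta}=-\mathcal Au,\qquad W_{\tau\tau}=\mathcal AW .
\]
For $\theta$ in a compact subset of $(0,\omega)$, interior estimates give $|\nabla^ju|\leq C(1+r^{-j})$. Also $W$ and $r\partial_rW$ are $\cO(r)$ at zero and decay exponentially at infinity. We may thus differentiate under the integral and integrate by parts twice, with no boundary terms. This gives $V_{\theta\theta}+V_{\tau\tau}=0$.

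Being bounded and harmonic, $V$ is the Poisson integral of its boundary values. The ray $\theta=0$ consists of $e$ followed by $\gamma_{\bar e}$, so that
\[
V(\sigma,0)=(\cL_kg)_e(\sigma)+\re^{-\kappa L_e\cosh\sigma}b_{\bar e}(\sigma).
\]
The same formula with $f$ in place of $e$ gives $V(\sigma,\omega)$. Evaluating the Poisson integral at $\theta=\pi$ and using oddness, we obtain
\begin{equation}\label{eq:wedge}
b_e(\tau)=\int_0^\infty\big(R_\omega(\tau,\sigma)V(\sigma,0)+T_\omega(\tau,\sigma)V(\sigma,\omega)\big)\,\rd\sigma .
\end{equation}

\emph{Step 3: moving the contour.} The identity \eqref{eq:wedge} extends to $|\Im\tau|\leq\delta$. The integrands in \eqref{eq:half} and \eqref{eq:wedge} are holomorphic and rapidly decreasing in the strip of half-width $\delta$. By Cauchy's theorem both integrals may be taken along $\cC$. Then \eqref{eq:wedge} shows that $b\in\cH$ and
\[
b=S\cL_kg+M(k)b .
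\]
On $\cC$ we have $\Re\cosh\tau\geq\cos\delta$, so $\|M(\ri\kappa)\|<1$ for large $\kappa$. Solving for $b$ and substituting in \eqref{eq:half} proves \eqref{eq:rep}.\qed

\subsection{Proof of Lemma \ref{lem:dense}}

Suppose that $b\in\cH$ satisfies $\langle b,\cL_kg\rangle=0$ for all $g\in\cV$. Fix a directed side $e$ of length $L$, and use $v=\cosh\tau$ as the variable on the arc $\Upsilon:=\cosh\cC$. Taking $g$ supported on this side gives
\[
\int_\Upsilon\big(b_e\,\re^{\ri ksv}+b_{\bar e}\,\re^{\ri k(L-s)v}\big)\,\rd v=0,\qquad0<s<L .
\]
Let $\nu$ be the measure on $\Upsilon\cup(-\Upsilon)$ which equals $b_e\,\re^{\ri kLv/2}\rd v$ on $\Upsilon$, and which on $-\Upsilon$ is the image of $b_{\bar e}\,\re^{\ri kLv/2}\rd v$ under $v\mapsto-v$. Putting $s=L/2+y$, we see that $\int\re^{\ri kyv}\rd\nu(v)=0$ for $|y|<L/2$.

From the definition of $\cC$, the support of $\nu$ lies in a strip $|\Im(\re^{-\ri\delta}v)|\leq C$. Since $k\in\Sigma$, we have $\int\re^{\eps|v|}\rd|\nu|<\infty$ for some $\eps>0$. The function
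\[
\xi\mapsto\int\exp(\ri\xi\re^{-\ri\delta}v)\,\rd\nu(v)
\]
is therefore holomorphic in $|\Im\xi|<\eps$. It vanishes on a segment through the origin, and hence on $\R$. Multiplying by $\exp(-\ri\xi\re^{-\ri\delta}w)$ and integrating over $\xi>0$, we find that the Cauchy transform $\int(v-w)^{-1}\rd\nu(v)$ vanishes for $w$ on one side of the strip.

Now $\Upsilon$ and $-\Upsilon$ are simple arcs running to infinity in opposite open half-planes, so the complement of their union is connected. Thus the Cauchy transform vanishes almost everywhere. Applying $\bar\partial$ gives $\nu=0$, so that $b_e=b_{\bar e}=0$.\qed

\subsection{Multiplicities}\label{sub:mult}

Let $G(k)$ be an operator family, meromorphic near $k_0$, whose singular Laurent coefficients have finite rank. Its \emph{degree} $\deg G$ at $k_0$ is the dimension of the space of principal parts of $G(k)x(k)$, as $x$ ranges over holomorphic germs. Equivalently, it is the rank of the bilinear form
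\begin{equation}\label{eq:res}
(x,y)\mapsto\operatorname{Res}_{k_0}\langle G(k)x(k),y(k)\rangle ,
\end{equation}
where $y$ ranges over holomorphic germs in the dual space. We use three standard facts.
\begin{enumerate}[(a)]
\item If $A_1,A_2,A_3$ are holomorphic, then $\deg(A_1GA_2+A_3)\leq\deg G$. This is immediate.
\item The degree of $(I-M)^{-1}$ is the order of the zero of $\det(I-M)$. This follows from the local factorisation of Gohberg and Sigal \cite{GS}, \cite[Appendix C]{DZ}.
\item The degree of $\chi\cR\chi$ is the multiplicity of the resonance. Indeed, as a function of $k^2$, the principal part of $\cR(k)x(k)$ is obtained from its residue by applying powers of $-\Delta-k_0^2$, and this operator preserves the range of the residue of $\cR$ \cite[\S4.2]{DZ}. The cut-off loses nothing, since these functions are real analytic in $D$.
\end{enumerate}

We first show that $\deg\Lambda=\deg\chi\cR\chi$. Let $\mathcal Eg$ be the solution for $k=\ri$ with data $g$, multiplied by a cut-off that equals one near $\overline\Omega$ and is supported where $\chi=1$. The solution for general $k$ is $\mathcal Eg+\cR(k)(\Delta+k^2)\mathcal Eg$. By Green's identity,
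\[
\int_\Gamma h\,\Lambda(k)g\,\rd s=\int_D\big(\cR(k)(\Delta+k^2)\mathcal Eg\big)\,(\Delta+k^2)\mathcal Eh\,\rd x+\text{an entire function of }k .
\]
So $\Lambda$ continues meromorphically to $\Sigma$, and $\deg\Lambda\leq\deg\chi\cR\chi$ by (a). Conversely, let $\cR_0(k)$ be the free resolvent, and let $\mathrm{SL}_k$ and $\mathrm{DL}_k$ be the single- and double-layer potentials. Green's representation theorem \cite[Chapter 7]{Mc} gives
\[
\cR(k)f=\cR_0(k)f-\big(\mathrm{DL}_k-\mathrm{SL}_k\Lambda(k)\big)\big(\cR_0(k)f\big)|_\Gamma .
\]
After cutting off, every operator on the right other than $\Lambda$ is holomorphic in $\Sigma$. So (a) gives the reverse inequality.

Next put $G:=(I-M)^{-1}S$, which is meromorphic in $\Sigma$ by the analytic Fredholm theorem. Since $(I-M)^{-1}=I+GE$, (a) shows that $\deg G=\deg(I-M)^{-1}$.

Finally we compare $\Lambda$ with $G$. By analytic continuation, \eqref{eq:rep} holds throughout $\Sigma$. The form \eqref{eq:res} depends continuously on finitely many Taylor coefficients of $x$ and $y$. Its rank is therefore unchanged if these coefficients are restricted to a dense subspace. So $\deg\Lambda$ can be computed using germs
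\[
g(k)=\sum_l(k-k_0)^lg_l,\qquad g_l\in\cV,
\]
with finitely many terms, and similar germs $h(k)$. By \eqref{eq:rep}, it equals the rank of the form \eqref{eq:res} for $G$, restricted to the germs $x=\cL_kg(k)$ and $y=\cL_kh(k)$. The $l$th Taylor coefficient of $x$ is $\cL_{k_0}g_l$ plus a term depending only on $g_0,\ldots,g_{l-1}$. Choosing $g_0,g_1,\ldots$ in turn and using Lemma \ref{lem:dense}, we can approximate any finite list of coefficients in $\cH$. Hence $\deg\Lambda=\deg G$. With (b) and (c), this proves Theorem \ref{thm:det}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We expand $F$ in its Fredholm series and evaluate each term by Laplace's method (Lemma \ref{lem:exp}). Near each logarithmic curve only a few terms matter, and their sum is a multiple of $Q_\rho$ (Lemma \ref{lem:local}). Rouch\'e's theorem then locates the zeros. Throughout this section $k\in U(\rho_0)$ for some fixed $\rho_0$, and $\Re k$ is large, so that \eqref{eq:gauss} applies.

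The operator $M(k)$ has the continuous kernel $S_{e,\bar f}(\tau,\sigma)\re^{\ri kL_f\cosh\sigma}$. We group the terms of the Fredholm series \cite[Chapter 3]{Si} according to the number $m_e$ of variables $\tau_{e,1},\ldots,\tau_{e,m_e}$ attached to each $e$. This gives $F=\sum_{p\geq0}\sum_{|\bm|=p}F_\bm$, where $F_{\mathbf 0}=1$ and
\begin{equation}\label{eq:Fm}
F_\bm(k):=\frac{(-1)^{|\bm|}}{\prod_em_e!}\int_{\cC^{|\bm|}}\det\big[S_{e,\bar f}(\tau_{e,i},\tau_{f,j})\big]_{(e,i),(f,j)}\prod_{e,i}\re^{\ri kL_e\cosh\tau_{e,i}}\,\rd\tau_{e,i} .
\end{equation}
Define
\[
X_{e,a}(k):=\frac{\sqrt{\pi/2}}{(2a+1)!}\,\frac{\re^{\ri kL_e}}{(-\ri kL_e)^{2a+3/2}},\qquad Y_\bm(k):=\prod_e\prod_{0\leq a<m_e}X_{e,a}(k).
\]

\begin{lem}\label{lem:exp}
For each $\bm$,
\begin{equation}\label{eq:laplace}
F_\bm(k)=\big(h_\bm+\cO(|k|^{-1})\big)Y_\bm(k).
\end{equation}
For each $N_0$ and all sufficiently large $p_0$,
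\begin{equation}\label{eq:tail}
F(k)=\sum_{|\bm|\leq p_0}F_\bm(k)+\cO(|k|^{-N_0}).
\end{equation}
\end{lem}

\begin{proof}
Insert \eqref{eq:taylor} into the determinant in \eqref{eq:Fm} and apply the Cauchy--Binet formula. For each $e$ the powers $\tau^{2a+1}$ that occur in the rows must be distinct, and the same holds for the columns. The term of lowest degree is therefore
\[
(-1)^{|\bm|}h_\bm\prod_e\bigg(\det\Big[\frac{\tau_{e,i}^{2a+1}}{(2a+1)!}\Big]_{1\leq i\leq m_e,\ 0\leq a<m_e}\bigg)^2 ,
\]
and all other terms have degree higher by at least two. The determinant is bounded on $\cC^{|\bm|}$. So, by \eqref{eq:gauss}, Laplace's method applies uniformly at the origin: we may keep only the lowest term, and replace $\cosh\tau$ by $1+\tau^2/2$ and $\cC$ by its tangent ray, with an error $\cO(|k|^{-1}|Y_\bm|)$.

The resulting integral factorises over $e$. For $t>0$, Andr\'eief's identity and the formula $\det[\Gamma(a+b+3/2)]_{a,b<m}=\prod_{a<m}a!\,\Gamma(a+3/2)$ give
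\begin{align*}
\frac1{m!}\int_{(0,\infty)^m}\det[\tau_i^{2a+1}]^2\prod_i\re^{-t\tau_i^2/2}\,\rd\tau_i
&=\det\Big[\tfrac12(2/t)^{a+b+3/2}\,\Gamma(a+b+\tfrac32)\Big]_{a,b<m}\\
&=\prod_{a<m}\frac{\sqrt{\pi/2}\,(2a+1)!}{t^{2a+3/2}} .
\end{align*}
Rotating the contour continues this to $t=-\ri kL_e$, and \eqref{eq:laplace} follows.

For \eqref{eq:tail}, let $s_1\geq s_2\geq\cdots$ be the singular values of $M(k)$. The sum $\sum_{|\bm|=p}F_\bm$ is $(-1)^p$ times the trace of the $p$th exterior power of $M(k)$. So it is bounded by the $p$th elementary symmetric function of the $s_i$. Put $\eta:=\rho_0L_{\max}$, fix $N>2\eta+2$, and let $N':=2nN$. Lemma \ref{lem:trace} gives $s_1\leq C|k|^\eta$ and $\sum_{i>N'}s_i\leq|k|^{-1}$. For $p\geq N'$ the symmetric function is thus at most $C|k|^{\eta N'}|k|^{-(p-N')}$, with $C$ independent of $p$. Summing over $p>p_0$ proves \eqref{eq:tail}.
\end{proof}

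An immediate consequence is that
\begin{equation}\label{eq:upper}
F(k)=1+\cO\big(|k|^{-3/2}\re^{-L_{\min}\Im k}\big),\qquad k\in U(\rho_0),\quad\Im k\geq0 .
\end{equation}
To describe $F$ below the real axis, we introduce the slope $\varrho(k):=-\Im k/\log\Re k$. Then
\begin{equation}\label{eq:size}
|X_{e,a}(k)|\asymp|k|^{\varrho(k)L_e-2a-3/2}.
\end{equation}
For a critical slope $\rho$ we also put
\[
z=z_\rho(k):=\re^{\ri k/(2\rho)}(-\ri k)^{-1/2}.
\]
If $\rho$ is not critical, then $d(\rho)=0$, the polynomial $Q_\rho$ is the nonzero constant $h_{\bm(\rho)}$, and $z$ plays no role in the next lemma.

\begin{lem}\label{lem:local}
For each $\rho\geq0$ there is an $\eps>0$ such that, in the zone $|\varrho(k)-\rho|\leq\eps$,
\begin{equation}\label{eq:local}
F(k)=Y_{\bm(\rho)}(k)\Big(Q_\rho(z)+\cO\big(|k|^{-\eps}(1+|z|)^{d(\rho)}\big)\Big).
\end{equation}
\end{lem}

\begin{proof}
Choose $\eps\in(0,1]$ so small that, throughout the zone, the exponent in \eqref{eq:size} is at least $\eps$ when $2a+3/2<\rho L_e$, and at most $-\eps$ when $2a+3/2>\rho L_e$. In particular $|Y_{\bm(\rho)}|\geq c$, so the error in \eqref{eq:tail} is acceptable if $N_0=1$.

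Let $\mathcal M$ be the set of indices $\bm(\rho)+\mathbf 1_J$ with $J\subset\mathcal J(\rho)$, and take $p_0$ large enough to include them all. For $e\in\mathcal J(\rho)$ and $a=m_e(\rho)$ we have $2\rho L_e=4a+3$. So $X_{e,a}$ is exactly the factor belonging to $e$ in \eqref{eq:Q}. Consequently
\[
\sum_{\bm\in\mathcal M}h_\bm Y_\bm=Y_{\bm(\rho)}Q_\rho(z),\qquad\max_{\bm\in\mathcal M}|Y_\bm|\leq C|Y_{\bm(\rho)}|(1+|z|)^{d(\rho)}.
\]
If $\bm\notin\mathcal M$, let $\bm'$ be the element of $\mathcal M$ nearest to $\bm$ in each coordinate. Then $Y_\bm/Y_{\bm'}$ is a nonempty product of factors $X_{e,a}$ with $2a+3/2>\rho L_e$, and factors $1/X_{e,a}$ with $2a+3/2<\rho L_e$. Each of these is $\cO(|k|^{-\eps})$. The result now follows from Lemma \ref{lem:exp}.
\end{proof}

We can now finish the proof of Theorem \ref{thm:main}. By Theorem \ref{thm:det} it suffices to locate the zeros of $F$ with $\Re k$ large. By \eqref{eq:upper} there are none with $\Im k\geq0$. Cover the interval $0\leq\varrho\leq\rho_0$ by finitely many of the zones of Lemma \ref{lem:local}, including one centred at each critical slope. A zone centred at a noncritical slope contains no zeros with $\Re k$ large.

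Let $\rho$ be critical and $d=d(\rho)$. Since $Q_\rho$ has degree exactly $d$, \eqref{eq:local} shows that at a zero of $F$ the value of $z$ is within $C|k|^{-\eps/d}$ of a root of $Q_\rho$. Write $z=\re^w$, where
\[
w:=\frac{\ri k}{2\rho}-\frac12\log(-\ri k).
\]
This is a conformal change of variable for large $\Re k$, since $\rd w/\rd k$ then has positive imaginary part. No root of $Q_\rho$ is zero. So the zeros of $F$ lie in discs of radius $C'q^{-\eps/d}$ about the points $w=\log z_{\rho,l}+2\pi\ri q$. If $C'$ is large, then $|Q_\rho(\re^w)|$ exceeds the error term in \eqref{eq:local} on the boundary of each disc. By Rouch\'e's theorem, the number of zeros in a disc equals the multiplicity of the corresponding root. The centre of the disc satisfies
\[
k=4\pi\rho q-2\ri\rho\log z_{\rho,l}-\ri\rho\log(-\ri k),
\]
where $\log(-\ri k)=\log(4\pi\rho q)-\ri\pi/2+\cO(q^{-1}\log q)$. This gives \eqref{eq:main}. It also shows that, for large $q$, the discs lie inside the zone and inside $U(\rho_0)$.\qed

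\section{The inverse problem}\label{sec:inverse}

We call two convex polygons \emph{isoresonant} if, for every $\rho_0$, their resonances in $U(\rho_0)$ coincide, apart from finitely many. This certainly holds if all their resonances coincide.

\begin{thm}\label{thm:inverse}
Let $\Omega$ and $\widetilde\Omega$ be isoresonant convex polygons.
\begin{enumerate}[(i)]
\item They have the same number of sides and the same side lengths, counted with repetition.
\item If a side length is not repeated, then the unordered pair of angles at the ends of that side is the same for both polygons.
\item They are congruent if the side lengths of $\Omega$ are distinct and its angles are distinct. They are also congruent if $\Omega$ is a triangle or a regular polygon.
\end{enumerate}
\end{thm}

For each $n$, the first condition in (iii) defines an open dense set of convex $n$-gons, of full measure. Nothing is assumed about $\widetilde\Omega$ beyond its being a convex polygon.

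Part (i) follows at once from the Weyl law \eqref{eq:weyl}. Its coefficient, as a function of $\rho_0$, determines the measure which places mass $L_j$ at $(2a+3/2)/L_j$ for each pair $(j,a)$. The leftmost atom gives $L_{\max}$, and its mass gives the number of sides of that length. We subtract the contribution of those sides and repeat.

The other parts need two lemmas. Quantities belonging to $\widetilde\Omega$ carry a tilde.

\begin{lem}\label{lem:same}
If $\Omega$ and $\widetilde\Omega$ are isoresonant then, for all $\rho_0$ and $N_0$, we have $F(k)/\widetilde F(k)=1+\cO(|k|^{-N_0})$ as $\Re k\to\infty$ in $U(\rho_0)$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:det}, the quotient $G:=F/\widetilde F$ is holomorphic in each region $U(\rho)$ for large $\Re k$. We claim that it is also bounded there. For $\Im k\geq0$, \eqref{eq:upper} gives
\begin{equation}\label{eq:Gup}
|G(k)-1|\leq C\re^{-L_{\min}\Im k}.
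\end{equation}
For $\Im k\leq0$ it is enough to consider a single zone of Lemma \ref{lem:local}. By part (i), the quantities $Y_{\bm(\rho)}$, $z$ and $d(\rho)$ are the same for both polygons. So \eqref{eq:local} bounds $G$ wherever $z$ lies outside small fixed discs about the roots of $\widetilde Q_\rho$. The remaining values of $k$ form components of bounded diameter inside the zone. On these the maximum principle gives the same bound, which proves the claim.

Now let $k_0\in U(\rho_0)$ and $\rho\geq4\rho_0$. For large $\Re k_0$, the disc with centre $k_0$ and radius $\rho\log\Re k_0$ lies in $U(2\rho)$. On the top third of its boundary, $\Im k\geq\frac14\rho\log\Re k_0$. We apply the sub-mean value inequality to $\log|G-1|$, using \eqref{eq:Gup} on this arc and boundedness on the rest. The result is $|G(k_0)-1|\leq C_\rho|k_0|^{-\rho L_{\min}/12}$, and $\rho$ is arbitrarily large.
\end{proof}

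\begin{lem}\label{lem:pair}
The numbers $\alpha(\omega)\alpha(\omega')$ and $\beta(\omega)+\beta(\omega')$ determine the unordered pair $\{\omega,\omega'\}\subset(\pi,2\pi)$.
\end{lem}

\begin{proof}
Put $y:=(x/\pi)^2$ in \eqref{eq:alphabeta}, and let $\zeta$ be the Riemann zeta function. The classical series for $\log\cos x$, $\log(x/\sin x)$ and $x^2/\sin^2x$ give
\[
-\log\alpha=\log\frac{\pi^4}4+\sum_{l\geq2}\frac{4^l-4}l\,\zeta(2l)\,y^l,\qquad
\beta=\frac{12}{\pi^2}+\frac{24}{\pi^2}\sum_{l\geq2}(2l-1)\,\zeta(2l)\,y^l .
\]
So $\beta$ is strictly increasing in $y$, and it determines $\omega$. The ratio of corresponding coefficients is proportional to $(4^l-4)/(l(2l-1))$, which is strictly increasing for $l\geq2$.

We now use the observation of Biernacki and Krzy\.z \cite{BK}. If $u_l,v_l>0$ and $u_l/v_l$ is strictly increasing, then $\sum u_ly^l/\sum v_ly^l$ is strictly increasing for $y>0$. Indeed, the numerator of its derivative is $\sum_{l>l'}(l-l')(u_lv_{l'}-u_{l'}v_l)y^{l+l'-1}>0$. Applied to the derivatives of our two series, this shows that $-\log\alpha$ is a strictly convex function of $\beta$. Thus, when $\beta(\omega)+\beta(\omega')$ is fixed, $-\log(\alpha(\omega)\alpha(\omega'))$ is a strictly increasing function of $|\beta(\omega)-\beta(\omega')|$.
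\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}(ii) and (iii)]
Let $k$ be real. By Lemma \ref{lem:exp}, the terms with $|\bm|\geq3$ contribute $\cO(k^{-9/2})$ to $F$. The kernel $S_{e,\bar f}$ vanishes unless $f$ ends where $e$ starts. As $n\geq3$, the only nonzero terms with $|\bm|\in\{1,2\}$ are those consisting of the two directions of one side $\Gamma_j$. With $t_j:=-\ri kL_j$, such a term equals
\[
-\int_\cC\int_\cC R_{\omega_j}(\tau,\sigma)\,R_{\omega_{j+1}}(\tau,\sigma)\,\re^{-t_j(\cosh\tau+\cosh\sigma)}\,\rd\tau\,\rd\sigma .
\]
By \eqref{eq:taylor},
\[
R_\omega(\tau,\sigma)=\alpha(\omega)\,\tau\sigma\Big(1-\tfrac16\beta(\omega)(\tau^2+\sigma^2)+\cO(|\tau|^4+|\sigma|^4)\Big).
\]
For the weight $\tau^2\re^{-t\tau^2/2}$, the means of $\tau^2$ and $\tau^4$ are $3/t$ and $15/t^2$. Taking one further term in Laplace's method, we obtain
\begin{equation}\label{eq:real}
F(k)=1-\frac\pi2\sum_{j=1}^n\alpha(\omega_j)\alpha(\omega_{j+1})\frac{\re^{2\ri kL_j}}{t_j^3}\Big(1-\frac{\beta(\omega_j)+\beta(\omega_{j+1})+5/4}{t_j}\Big)+\cO(k^{-9/2}).
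\end{equation}
By Lemma \ref{lem:same}, $F-\widetilde F=\cO(k^{-5})$. A finite exponential sum with distinct real frequencies tends to zero only if all its coefficients vanish. So, for every $L$, the coefficients of $k^{-3}\re^{2\ri kL}$ and of $k^{-4}\re^{2\ri kL}$ in \eqref{eq:real} are the same for both polygons. If only one side has length $L$, Lemma \ref{lem:pair} gives (ii).

Suppose that $\Omega$ has distinct side lengths and distinct angles. By (ii), in both polygons the angle $\omega_j$ occurs at exactly two ends of sides, one on the side of length $L_{j-1}$ and one on the side of length $L_j$. The two ends meeting at any vertex carry the same angle, so these two ends must meet in $\widetilde\Omega$. The cyclic sequences of lengths and angles therefore agree up to reversal, and the polygons are congruent. For triangles, congruence follows from (i).

Finally let $\Omega$ be regular. By (i), $\widetilde\Omega$ is equilateral, with the same number of sides and the same side length. Given $a\geq1$, choose a noncritical $\rho$ such that $m_j(\rho)=a$ for all $j$. Let $k\to\infty$ along the curve $\varrho(k)=\rho$. Lemmas \ref{lem:local} and \ref{lem:same}, with \eqref{eq:hsym}, give
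\begin{equation}\label{eq:prodB}
\prod_jB(\omega_j;a,a)=\prod_jB(\widetilde\omega_j;a,a).
\end{equation}
For a positive weight $w$, let $H_a(w):=\det\big[\frac2\pi\int_0^\infty\mu^{2i+2i'+2}w(\mu)\,\rd\mu\big]_{0\leq i,i'<a}$. From \eqref{eq:form},
\[
|B(\omega;a,a)|=H_a(\widehat T_\omega+\widehat R_\omega)\,H_a(\widehat T_\omega-\widehat R_\omega).
\]
Put $\vartheta:=\omega-\pi$. Since $\widehat R_\omega/\widehat T_\omega\leq\vartheta/\pi<1$, both weights lie between positive multiples of $\re^{-\vartheta\mu}$. The determinant $H_a$ is increasing in $w$ and homogeneous of degree $a$, and $H_a(\re^{-\vartheta\mu})=\vartheta^{-2a^2-a}H_a(\re^{-\mu})$. Hence
\[
\log|B(\omega;a,a)|=2\log H_a(\re^{-\mu})-4a^2\log\vartheta+\cO(a),\qquad a\to\infty .
\]
So \eqref{eq:prodB} implies that $\prod_j(\widetilde\omega_j-\pi)=\prod_j(\omega_j-\pi)=(2\pi/n)^n$. We also have $\sum_j(\widetilde\omega_j-\pi)=2\pi$. This is the case of equality in the inequality of arithmetic and geometric means, so $\widetilde\Omega$ is regular.
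\end{proof}

\section{Discussion -- extensions and open questions}\label{sec:disc}

None of the extensions mentioned in this section is proved here. The most natural question left open is whether Theorem \ref{thm:inverse}(iii) holds for every convex polygon. Lemma \ref{lem:same} shows that the resonances determine the whole asymptotic expansion of $F$, of which \eqref{eq:real} uses only two orders. The higher terms describe waves that travel along several consecutive sides, so they carry information about the order of the sides. When lengths are repeated, different paths share a frequency, and we do not know how to separate their contributions in general.

For sound-hard polygons we expect the same argument to apply, with the normal derivatives on the rays $\gamma_e$ as unknowns and with even kernels in place of odd ones. The critical slopes should then be $(2a+1/2)/L_j$.

Theorem \ref{thm:det} is valid in a whole sector, but our analysis of $F$ involves only boundedly many powers on each side. Counting the resonances in a sector would require estimates of \eqref{eq:Fm} with $|\bm|$ comparable to $|k|$. Finally, for nonconvex polygons the half-planes and wedges of \S\ref{sec:det} need not lie in $D$. The quarter-plane representations of \cite{CHLT} suggest a first class of such polygons to consider.

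\end{document}
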